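\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Albanese dimension of Galois covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $X$ be a rationally connected variety over $\C$, for instance a
projective space, and let $Y$ be a Galois cover of $X$ with group $G$
and arbitrary branch locus. Although $X$ has no holomorphic
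$1$-forms, $Y$ can have many. We ask how large the Albanese
dimension $\alpha(Y)$, that is, the dimension of the image of $Y$ in
$\Alb(Y)$, can be in terms of $G$. The question is birational, so we
always take $Y$ to be smooth and projective with a faithful
$G$-action, and $X$ to be a smooth projective model of $Y/G$.

For double covers the answer goes back to de Franchis \cite{dF}. The
wedge product of two $1$-forms is invariant, hence zero, and so
$\alpha(Y)\leq 1$. Cyclic covers of higher degree have been studied
mostly for surfaces \cite{Zar, CC, Tok, Lib, ACL}, and there
$\alpha(Y)=2$ does occur. In arbitrary dimension, the argument of
de Franchis gives $\alpha(Y)\leq n-1$ for cyclic covers of degree $n$.
Alzati and Pirola \cite{AP} proved the same bound for all covers of
projective space of degree $n$; see also the survey \cite{CM}. This
is the best general bound that we know of in the literature.

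We show that for cyclic covers of prime degree the correct bound does
not grow with the degree at all.

\begin{thm}\label{prime.thm}
Let $Y$ be a cyclic cover of prime degree $p$ of a rationally
connected variety. Then one of the following holds:
\begin{enumerate}
\item $\alpha(Y)\leq 2$.
\item $p=7$, $\alpha(Y)=3$, and $\Alb(Y)$ is the Jacobian of the curve
$y^2=x^7+1$.
\end{enumerate}
\end{thm}

The value $2$ is attained for every odd $p$, and the second case also
occurs. Thus, apart from one exception, the irregularity of these
covers always comes from curves or from cyclic multiple planes.

\begin{cor}\label{plane.cor}
Let $p\neq 7$ be a prime and $f$ a rational function on $\PP^N$ which
is not a $p$th power. Assume that a smooth projective model $Y$ of
$z^p=f$ has a nonzero holomorphic $1$-form. Then
$$
f=h^p\cdot (F\circ\phi),
$$
where $\phi:\PP^N\dashrightarrow \PP^d$ is dominant, $d\in\{1,2\}$,
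and $h,F$ are rational functions. Moreover, every holomorphic
$1$-form on $Y$ is pulled back from a smooth projective model of
$w^p=F$.
\end{cor}

For other groups, even cyclic ones, $\alpha(Y)$ is unbounded, as one
sees from products of curves. It is then natural to treat one
representation at a time.

\begin{defn}
Let $M$ be an irreducible complex representation of $G$. Let
$V_M\subset H^0(Y,\Omega^1_Y)$ be the sum of all subrepresentations
that are isomorphic to a Galois conjugate of $M$. This is the space
of $1$-forms on a quotient of $\Alb(Y)$, the generalized Prym variety
of $M$. We write $\alpha_M(Y)$ for the dimension of the image of $Y$
in this quotient.
\end{defn}

\begin{thm}\label{main.thm}
Let $G$ be any finite group and $Y$ a $G$-cover of a rationally
connected variety. Then
$$
\alpha_M(Y)<6\dim M
$$
for every irreducible representation $M$ of $G$. The constant $6$ can
be replaced by $5$ if $|G|$ is not divisible by $6$, and by $4$ if
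$|G|$ is a prime power.
\end{thm}

For $\dim M=1$ the resulting bounds $5$, $4$ and $3$ are all attained.
For every $m$ there are examples with $\dim M=m$ and
$\alpha_M(Y)=5m$. When $m\geq 2$, we do not determine where the
maximum lies between $5m$ and $6m-1$.

For abelian groups we also obtain an optimal bound for the full
Albanese dimension. It is logarithmic, rather than linear, in the
degree.

\begin{thm}\label{abelian.thm}
Let $G$ be a finite abelian group and $Y$ a $G$-cover of a rationally
connected variety. Then
\begin{enumerate}
\item $\alpha(Y)\leq 5\log_6|G|$, and
\item $\alpha(Y)\leq 3r$ if $|G|$ is a product of $r$ primes, not
necessarily distinct.
\end{enumerate}
In each of these, equality holds for covers of arbitrarily large
dimension.
\end{thm}

The constants come from quotients of Abelian varieties. Koll\'ar and
Larsen \cite{KL} showed that the uniruledness of such a quotient is
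decided by the criterion of Reid and Tai \cite{Reid, Tai}, and that
the rationality of the representation on $H^1$ leaves few ways for the
criterion to fail. Our proofs carry this over to arbitrary varieties
mapping to an Abelian variety. The following statement is the closest
in form to theirs.

\begin{thm}\label{kod.thm}
Let a finite abelian group $G$ act on a smooth projective variety $Y$
and on an Abelian variety $A$. Let $Y\to A$ be an equivariant morphism
which is generically finite onto its image. For $g\in G$, let $d(g)$
be the dimension of the image of $Y$ in the largest quotient of $A$ on
which $g$ acts as a translation.
\begin{enumerate}
\item If $d(g)\leq \dim Y-6$ for every $g\neq 1$, then
$\kappa(Y/G)\geq 0$.
\item If $d(g)\leq \dim Y-7$ for every $g\neq 1$, then
$\kappa(Y/G)=\kappa(Y)$.
\end{enumerate}
\end{thm}

On an Abelian variety, linearly independent $1$-forms have nonzero
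wedge product. On $Y$ this is no longer so, and it could happen that
the only nonzero products are those of eigenforms of very small age.
The main point is to exclude this. By a transcendence argument of Ax
\cite{Ax1, Ax2}, every unexpected relation between $1$-forms is
explained by a quotient of $\Alb(Y)$. This leaves enough nonzero
products for the Reid--Tai condition to hold on average.

\section{Spaces of $1$-forms}

In this section $Y$ is any smooth projective variety with an action of
a finite group $G$. Set $L:=\C(Y)$ and let $\Omega_L$ be the
$L$-vector space of rational $1$-forms.

\begin{defn}
For a subspace $U\subset H^0(Y,\Omega_Y^1)$, the {\it rank} $\rk U$ is
the dimension of its $L$-span $LU\subset\Omega_L$. We call $U$
{\it free} if $\rk U=\dim U$.

A subspace $R\subset H^0(Y,\Omega_Y^1)$ is {\it rational} if
$R\oplus\overline R\subset H^1(Y,\C)$ is defined over $\Q$.
Equivalently, $R$ is the pull back of the space of $1$-forms on a
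quotient $A_R$ of $\Alb(Y)$. If $L_R\subset L$ is the function field
of the image of $Y$ in $A_R$, then $LR=L\,dL_R$. In particular,
$\rk R$ is the dimension of this image.

A minimal nonzero $G$-stable rational subspace is called
{\it simple}.
\end{defn}

There are only countably many rational subspaces, and they are closed
under sums and intersections. Since $H^1(Y,\Q)$ has a $G$-invariant
polarization, a $G$-stable rational subspace has a $G$-stable rational
complement in any larger one. In particular, it is a direct sum of
simple subspaces.

Let $R$ be $G$-stable and rational and let $M$ be an irreducible
representation. The number
\begin{equation}\label{mult.eq}
\mult_M(R)+\mult_{M^*}(R)
\end{equation}
is the multiplicity of $M$ in $R\oplus\overline R$. Hence it does not
change if $M$ is replaced by a Galois conjugate.

\begin{lem}\label{fiber.lem}
Let $\C\subset K\subset L$ be a subfield which is algebraically closed
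in $L$, and set $R(K):=H^0(Y,\Omega_Y^1)\cap L\,dK$.
\begin{enumerate}
\item $R(K)$ is rational.
\item Let $\omega_1,\dots,\omega_s$ be holomorphic $1$-forms, linearly
independent over $\C$ modulo $R(K)$. If $c_i\in K$ and
$\sum c_i\omega_i\in L\,dK$, then every $c_i$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
After a birational modification of $Y$, the inclusion $K\subset L$ is
given by a morphism $Y\to S$ with connected fibers. It is smooth over
a dense open set $S^0\subset S$. A rational $1$-form lies in $L\,dK$
iff its restriction to a general fiber $Y_t$ is zero.

The kernel of $H^1(Y,\Q)\to H^1(Y_t,\Q)$ is a sub-Hodge structure which
does not depend on $t\in S^0$. A holomorphic $1$-form on $Y_t$ is zero
iff its cohomology class is zero. So $R(K)$ is the $(1,0)$-part of this
kernel, proving (1).

In (2), for general $t$ the holomorphic form $\sum c_i(t)\omega_i$
vanishes on $Y_t$, thus it lies in $R(K)$. Therefore $c_i(t)=0$ for
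every $i$.
\end{proof}

The next result is an equivariant form of Ax's theorem on analytic
subgroups \cite{Ax2}, and the use of Lie derivatives in the proof is
taken from \cite{Ax1}. For related statements, in the tradition of the
Castelnuovo--de Franchis theorem, see \cite{Ran, Cat}.

\begin{prop}\label{ax.prop}
Let $R_0\subset U\subset V$ be $G$-stable subspaces of
$H^0(Y,\Omega^1_Y)$ such that $R_0$ and $V$ are rational. Then there is
a $G$-stable rational subspace $R$ such that $R_0\subset R\subset V$
and
$$
\rk U\geq \rk R+\dim U/(U\cap R).
$$
\end{prop}

\begin{proof}
Let $\mathcal D$ be the space of rational vector fields $D$ such that
$\omega(D)=0$ for every $\omega\in U$, and set
$$
K:=\{f\in L: Df=0 \text{ for every } D\in\mathcal D\}.
$$
This is a $G$-stable subfield, algebraically closed in $L$. The
annihilator of $\mathcal D$ in $\Omega_L$ is $LU$, so $f\in K$ iff
$df\in LU$. In particular $L_{R_0}\subset K$, and hence
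$R_0\subset R(K)$. Set $R:=R(K)\cap V$.

Let $f_1,\dots,f_d$ be a transcendence basis of $K$ over $\C$; then
$\rk R\leq d$. Let $\omega_1,\dots,\omega_s\in U$ give a basis of
$U/(U\cap R)$. These forms are independent modulo $R(K)$, since
$U\cap R=U\cap R(K)$. The forms
$$
df_1,\dots,df_d,\ \omega_1,\dots,\omega_s
$$
lie in $LU$, so it is enough to prove that they are independent over
$L$.

If not, take a relation $\sum c_j\eta_j=0$ among them with as few
terms as possible, and scale it so that one coefficient is $1$. Let
$D\in\mathcal D$. Each $\eta_j$ is closed and $\eta_j(D)=0$, hence its
Lie derivative along $D$ is zero. Differentiating the relation gives
$\sum (Dc_j)\eta_j=0$. This has fewer terms, so $Dc_j=0$ for every $j$.
Thus all the $c_j$ lie in $K$. By Lemma~\ref{fiber.lem}, no $\omega_i$
appears in the relation. This is impossible, as the $df_i$ are
independent.
\end{proof}

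\begin{cor}\label{step.cor}
Let $V=R\oplus P$, where $R$ is $G$-stable and rational and $P$ is
simple. Let $U\subset P$ be a $G$-stable subspace with
$\dim U\leq \rk V-\rk R$. Then
$$
\rk(R\oplus U)=\rk R+\dim U.
$$
\end{cor}

\begin{proof}
Apply Proposition~\ref{ax.prop} to $R\subset R\oplus U\subset V$. The
rational subspace it provides is either $R$ or $V$. In both cases we
get $\rk(R\oplus U)\geq \rk R+\dim U$. The opposite inequality is
clear.
\end{proof}

We also need the following version of the argument of de Franchis.

\begin{lem}\label{2form.lem}
Let $V=R\oplus P$ be as in Corollary~\ref{step.cor} and assume that
$\rk R<\rk V$. If an irreducible representation $M$ occurs in $R$ and
$M^*$ occurs in $P$, then $Y$ has a nonzero $G$-invariant holomorphic
$2$-form.
\end{lem}

\begin{proof}
Choose dual bases $\{\omega_i\}$ of $M\subset R$ and $\{\omega'_i\}$ of
$M^*\subset P$. Then $\eta:=\sum\omega_i\wedge\omega'_i$ is
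$G$-invariant.

Let $K$ be the algebraic closure of $L_R$ in $L$, with transcendence
basis $f_1,\dots,f_d$. Since $L\,dK=LR$, the rational subspace
$R(K)\cap P$ is $G$-stable. It is not $P$ because $\rk R<\rk V$, hence
it is zero. We can write $\omega_i=\sum_j c_{ij}\,df_j$ where the
$c_{ij}\in K$ are not all zero. Then
$$
\eta=\sum_j df_j\wedge\Bigl(\sum_i c_{ij}\omega'_i\Bigr).
$$
If $\eta=0$, then $\sum_i c_{ij}\omega'_i\in L\,dK$ for every $j$,
contrary to Lemma~\ref{fiber.lem}.
\end{proof}

\section{The Reid--Tai condition on average}

From now on $G$ acts faithfully on $Y$ and $X$ is a smooth projective
model of $Y/G$. We use two standard facts. First,
$H^0(X,\Omega^i_X)=H^0(Y,\Omega_Y^i)^G$ for every $i$. Second, if $X$ is
rationally connected, then $(\Omega^1_X)^{\otimes r}$ has no nonzero
sections for $r>0$ \cite[IV.3.8]{Kol}.

\begin{defn}
Let $g$ be an automorphism of finite order of a complex vector space
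$U$, with eigenvalues $\exp(2\pi i r_j)$ where $0\leq r_j<1$. Its
{\it age} \cite{IR} is $\age(g|U):=\sum r_j$.
\end{defn}

\begin{prop}\label{rt.prop}
Let $U_1,\dots,U_N\subset H^0(Y,\Omega^1_Y)$ be free $G$-stable
subspaces, all of dimension $k>0$. Set
$$
w(g):=\frac1N\sum_{j=1}^N\age(g|U_j).
$$
Assume that $w(g)\geq 1$ whenever $g$ acts nontrivially on some $U_j$.
Then
\begin{enumerate}
\item $X$ is not rationally connected,
\item if $k=\dim Y$, then $\kappa(X)\geq 0$, and
\item if $k=\dim Y$ and $w(g)>1$ for every $g\neq 1$, then
$\kappa(X)=\kappa(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta_j$ be the wedge product of a basis of $U_j$. It is a nonzero
$k$-form on which $G$ acts by a character. Therefore
$$
\tau:=(\eta_1\otimes\cdots\otimes\eta_N)^{\otimes |G|}
$$
descends to a nonzero rational section of $(\Omega^k_X)^{\otimes r}$,
where $r=N|G|$. We claim that it has no poles.

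Let $\pi:Y'\to X$ be the normalization of $X$ in $L$, let $D\subset X$
be a prime divisor, and let $y$ be a general point of a component of
$\pi^{-1}(D)$. Then $Y'$ is smooth at $y$ and $Y'\dashrightarrow Y$ is
defined there. So the elements of $U_j$ are holomorphic near $y$.
There are local analytic coordinates $t,x_2,x_3,\dots$ at $y$ and
$x,x_2,x_3,\dots$ at $\pi(y)$ such that $D=(x=0)$ and $x=t^\nu$. The
stabilizer of $y$ is generated by an element $g$ which multiplies $t$
by $\exp(2\pi i/\nu)$ and fixes the $x_l$.

If $g$ acts trivially on every $U_j$, then the elements of $U_j$ descend
to holomorphic $1$-forms near $\pi(y)$, and $\tau$ has no pole along
$D$.

Otherwise, choose a basis of eigenvectors of $g$ in each $U_j$; this
changes $\eta_j$ only by a constant. Let $\omega$ be an eigenvector
with eigenvalue $\exp(2\pi i b/\nu)$, where $0\leq b<\nu$. Its
coefficients with respect to the invariant forms $dt/t,dx_2,dx_3,\dots$
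are holomorphic eigenfunctions with the same eigenvalue. Hence
$\omega=t^b\pi^*\varphi$, where $\varphi$ is a $1$-form with at worst a
logarithmic pole along $D$. A wedge product of such forms $\varphi$ has
at worst a simple pole along $D$. Thus
$$
\eta_j=t^{\nu(\age(g|U_j)-1)}\cdot\pi^*(\text{a holomorphic $k$-form}),
$$
and $\tau$ vanishes along $D$ to order at least $r(w(g)-1)\geq 0$.
This proves the claim. Since $\Omega_X^k$ is a direct summand of
$(\Omega_X^1)^{\otimes k}$, we obtain (1) and (2).

Under the assumptions of (3), $\tau$ is a section of $rK_X-B$, where $B$
is the reduced branch divisor of $\pi$. By the Hurwitz formula,
$K_{Y'}\sim_{\Q}\pi^*(K_X+\Delta)$ for some $0\leq\Delta\leq B$. Thus
$$
\kappa(Y)\leq\kappa(X,K_X+B)\leq\kappa\bigl(X,(r+1)K_X\bigr)=\kappa(X).
$$
The inequality $\kappa(X)\leq\kappa(Y)$ always holds.
\end{proof}

Next we bound ages on rational subspaces from below, by averaging over
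Galois conjugates as in \cite[Sec.~4]{KL}. For $n\geq 2$ set
$$
\beta(n):=
\begin{cases}
n & \text{if $n=2$ or $n=3$,}\\
4 & \text{if $n\geq 4$ is a prime power,}\\
6 & \text{if $6$ divides $n$,}\\
5 & \text{otherwise.}
\end{cases}
$$
Note that $\beta(n)\leq\min\{n,6\}$, and that $\beta(d)\leq\beta(n)$ if
$d\geq 2$ divides $n$.

\begin{lem}\label{age.lem}
Let $V$ be a $g$-stable rational subspace on which $g^n$ acts
trivially, where $n\geq 2$. Then
$$
\age(g|V)\geq \frac{\dim V-\dim V^g}{\beta(n)}.
$$
\end{lem}

\begin{proof}
Let $\|x\|$ be the distance from $x$ to the nearest integer, and let
$a(d)$ be the mean of $\|j/d\|$ over $j\in(\Z/d)^*$. An eigenvalue
$\exp(2\pi i x)$ contributes at least $\|x\|=\|-x\|$ to the age. On
$V\oplus\overline V$, all primitive $d$th roots of unity have the same
multiplicity. So the eigenvalues of order $d$ on $V$ contribute at
least $a(d)$ on average. It remains to show that $a(d)\geq 1/\beta(d)$
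for $d\geq 2$.

The sum of $\|j/d\|$ over all $j\in\Z/d$ is $\frac d4$ for even $d$ and
$\frac d4-\frac1{4d}$ for odd $d$. Write $d=2^su$ with $u$ odd. M\"obius
inversion gives
$$
a(d)=\frac14-\frac{\mu(2^s)}{4u\,\varphi(d)}\prod_{p\mid u}(1-p),
$$
where $\mu$ and $\varphi$ are the functions of M\"obius and Euler. Thus
$a(d)=\frac14$ if $4$ divides $d$, and $a(d)>\frac14$ if $d$ is an odd
prime power. In general $a(d)\geq \frac14-\frac1{4u}$, which is at
least $\frac15$ for $u\geq 5$. The remaining values are
$a(2)=\frac12$, $a(3)=\frac13$ and $a(6)=\frac16$.
\end{proof}

\section{Covers with arbitrary group}

\begin{say}[Proof of Theorem~\ref{main.thm}]
The subspace $V_M$ is rational, being the image of a central
idempotent of $\Q[G]$, and $\alpha_M(Y)=\rk V_M$. If $M$ is trivial
then $V_M=0$, so assume that it is not. Set $m:=\dim M$ and
$\beta:=\beta(|G|)$. We prove that $\rk V_M<\beta m$.

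Assume the contrary, and let $V\subset V_M$ be minimal among the
$G$-stable rational subspaces of rank at least $\beta m$. Decompose it
into irreducible representations,
$$
V=\bigoplus_{i\in\Z/q}M_i.
$$
Each $M_i$ is a Galois conjugate of $M$, and $q\geq\beta$.

We claim that, for a suitable numbering, there are free $G$-stable
subspaces $U_j\subset V$ such that
\begin{equation}\label{U.eq}
U_j\cong M_{j+1}\oplus\cdots\oplus M_{j+\beta}
\quad\text{for every } j\in\Z/q.
\end{equation}
Let us first see that this is enough. If $g$ acts nontrivially on
some $U_j$, then it acts nontrivially on every $M_i$, because Galois
conjugate representations have the same kernel. So
$\dim V-\dim V^g\geq q$, and Lemma~\ref{age.lem} gives
$$
\frac1q\sum_j\age(g|U_j)=\frac{\beta}{q}\age(g|V)\geq 1.
$$
By Proposition~\ref{rt.prop}, $X$ is not rationally connected, a
contradiction.

If $V$ is simple, then the sums in (\ref{U.eq}) are themselves free,
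by Corollary~\ref{step.cor} with $R=0$.

Otherwise write $V=P_1\oplus\cdots\oplus P_l$, where the $P_i$ are
simple and $l\geq 2$. Let $\Phi_i$ be the set of isomorphism classes
of irreducible representations that occur in $P_i$, and $\Phi_i^*$ the
set of their duals. By (\ref{mult.eq}), $\Phi_i\cup\Phi_i^*$ is the set
of all Galois conjugates of $M$. Since $V$ is minimal, omitting any
$P_j$ lowers the rank. There are no invariant $2$-forms, so
Lemma~\ref{2form.lem} shows that
$$
\Phi_i\cap\Phi_j^*=\emptyset\quad\text{for } i\neq j.
$$
Hence $\Phi_i\subset\Phi_j$. Thus the $\Phi_i$ are all equal to one set
$\Phi$, and $\Phi\cap\Phi^*=\emptyset$. Let $W$ be the direct sum of
the members of $\Phi$. Using (\ref{mult.eq}) again, we see that every
$G$-stable rational subspace $R\subset V$ is a multiple of $W$, and so
is $V/R$.

Number the $M_i$ so that their isomorphism classes run through $\Phi$
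periodically. Fix $j$ and let $T$ be the representation on the right
hand side of (\ref{U.eq}). The multiplicities of the members of $\Phi$
in $T$ differ by at most $1$. Therefore, for every $G$-stable rational
$R\subset V$, a general $G$-map $T\to V/R$ is injective or surjective.
Every such map lifts to $V$, and there are only countably many $R$.
So there is one $G$-map $T\to V$ such that each of the composites
$T\to V/R$ is injective or surjective. Taking $R=0$ and using
$\dim T\leq \dim V$, we see that $T\to V$ is injective. Let $U_j$ be
its image.

Finally, apply Proposition~\ref{ax.prop} to $0\subset U_j\subset V$ and
let $R$ be the resulting subspace. If $U_j\to V/R$ is injective, then
$\rk U_j\geq \dim U_j$. If it is surjective, then
$$
\rk U_j\geq\rk R+\dim V/R\geq\rk V\geq\beta m=\dim U_j.
$$
In both cases $U_j$ is free, as claimed.\qed
\end{say}

\section{Abelian covers}

When $G$ is abelian, we can work with all the characters at the same
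time.

\begin{say}[Admissible sets]\label{adm.say}
Let $G$ be abelian and $V$ a $G$-stable rational subspace. Write
$V=P_1\oplus\cdots\oplus P_l$ with $P_i$ simple, and set
$$
k_i:=\rk(P_1\oplus\cdots\oplus P_i)-\rk(P_1\oplus\cdots\oplus P_{i-1}).
$$
Thus $0\leq k_i\leq\dim P_i$ and $\sum k_i=\rk V$. Fix a basis of
$G$-eigenvectors in each $P_i$. Call a set of these basis vectors
{\it admissible} if it has at most $k_i$ elements from $P_i$ for every
$i$.

By Corollary~\ref{step.cor}, the elements taken from $P_i$ are
independent over $L$ modulo the $L$-span of
$P_1\oplus\cdots\oplus P_{i-1}$. Hence every admissible set spans a free
$G$-stable subspace.
\end{say}

\begin{prop}\label{ab.prop}
Let $G$ be abelian and $V$ a nonzero $G$-stable rational subspace. Then
there are free $G$-stable subspaces $U_1,\dots,U_N\subset V$, each of
dimension $\rk V$, such that
$$
\frac1N\sum_{j=1}^N\age(g|U_j)\geq\frac{\rk V-\rk V^g}{\beta(n)}
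$$
for every $g\in G$ of order $n\geq 2$.
\end{prop}

\begin{proof}
Let the $U_j$ be the spans of all the maximal admissible sets. A basis
vector of $P_i$ belongs to a fraction $k_i/\dim P_i$ of these sets. So
the left hand side equals
$$
\sum_i\frac{k_i}{\dim P_i}\age(g|P_i).
$$
Since $G$ is abelian, the rational subspace $P_i^g$ is $G$-stable,
hence it is $0$ or $P_i$. Let $I$ be the set of those $i$ for which
$P_i^g=0$. By Lemma~\ref{age.lem}, the above sum is at least
$\sum_{i\in I}k_i/\beta(n)$. On the other hand, $V^g$ contains an
admissible set with $\sum_{i\notin I}k_i$ elements. Thus
$\sum_{i\in I}k_i\geq \rk V-\rk V^g$.
\end{proof}

\begin{say}[Proof of Theorem~\ref{kod.thm}]
We may assume that $G\neq 1$. Let $V$ be the pull back of
$H^0(A,\Omega^1_A)$. Then $\rk V=\dim Y$ and $\rk V^g=d(g)$. In
particular, the assumptions imply that $G$ acts faithfully on $Y$. For
the subspaces given by Proposition~\ref{ab.prop} and for $g\neq 1$, we
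have $w(g)\geq 1$ in the first case and $w(g)\geq\frac76$ in the
second. Now apply Proposition~\ref{rt.prop}.\qed
\end{say}

\begin{say}[Proof of Theorem~\ref{abelian.thm}]
We use induction on $|G|$. There is nothing to prove if $\alpha(Y)=0$.
Otherwise apply Proposition~\ref{ab.prop} to $V=H^0(Y,\Omega^1_Y)$.
Since $X$ is rationally connected, Proposition~\ref{rt.prop} shows that
there is a $g\in G$ of order $n\geq 2$ such that
$$
\delta:=\rk V-\rk V^g\leq\beta(n)-1.
$$
Let $Y_1$ be an equivariant resolution of $Y/\langle g\rangle$. It is a
cover of $X$ with group $G/\langle g\rangle$, and
$\alpha(Y_1)=\rk V^g=\alpha(Y)-\delta$.

By concavity, $x-1\leq 5\log_6x$ for $1\leq x\leq 6$. Hence
$$
\delta\leq 5\log_6\beta(n)\leq 5\log_6 n.
$$
Furthermore, $\delta\leq 3$ if $n$ is prime, and $\delta\leq 5$ if $n$
has at least two prime factors, counted with multiplicity. Thus both
inequalities for $Y$ follow from those for $Y_1$. Cases of equality are
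given in Section~\ref{ex.sec}.\qed
\end{say}

\section{Covers of prime degree}

For $G=\Z/p$, Theorem~\ref{abelian.thm} gives $\alpha(Y)\leq 3$. To go
further, we look for invariant $3$-forms. After choosing a generator of
$G$, we identify the characters of $G$ with the elements of $\F_p$. A
subset $\Phi\subset\F_p^*$ is a {\it CM type} if $\F_p^*$ is the
disjoint union of $\Phi$ and $-\Phi$.

\begin{lem}\label{triple.lem}
Let $p\geq 5$ be a prime and $\Phi\subset\F_p^*$ a CM type.
\begin{enumerate}
\item There are $a,b,c\in\Phi$ such that $a\neq b$ and $a+b+c=0$.
\item If $p\geq 7$, then $a,b,c$ can be chosen to be distinct, unless
$p=7$ and $\Phi$ is a multiple of $\{1,2,3\}$, or $p=11$ and $\Phi$ is a
multiple of $\{1,3,4,5,9\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be the number of triples $(a,b,c)\in\Phi^3$ with sum $0$. Set
$\epsilon=1$ on $\Phi$ and $\epsilon=-1$ on $-\Phi$. The expression
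$$
1+\epsilon(a)\epsilon(b)+\epsilon(b)\epsilon(c)+\epsilon(c)\epsilon(a)
$$
is $4$ if the three signs agree, and $0$ otherwise. Add it up over the
$(p-1)(p-2)$ triples of nonzero elements with sum $0$. Since
$\sum_a\epsilon(a)=0$, the sum of $\epsilon(a)\epsilon(b)$ over the
pairs with $a+b\neq 0$ is $p-1$. Thus
$$
8T=(p-1)(p-2)+3(p-1)=p^2-1.
$$
As $p\neq 3$, the three entries of a triple are never all equal. This
proves (1).

Let $s$ be the number of $a\in\Phi$ such that $-2a\in\Phi$. Exactly $3s$
of the triples have a repeated entry. If there are no others, then
$$
\frac{p^2-1}{24}=s\leq\frac{p-1}2,
$$
and so $p\leq 11$. If $p=11$ then $\Phi$ is stable under multiplication
by $-2$, which generates the subgroup $\{1,3,4,5,9\}$. If $p=7$ then
$s=2$. Since $-2$ generates $\F_7^*$, this means that
$\Phi=\{a,-2a,4a\}=4a\cdot\{1,2,3\}$ for some $a$.
\end{proof}

The next statement assumes much less about $X$ than rational
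connectedness. For example, it applies to smooth complete
intersections of dimension at least $4$ in projective space.

\begin{thm}\label{forms.thm}
Let $Y$ be a cyclic cover of prime degree $p$ of a smooth projective
variety $X$ such that $H^0(X,\Omega^i_X)=0$ for $i=1,2,3$. Assume that
$\alpha(Y)\geq 3$. Then, for a suitable generator of $G$, one of the
following holds:
\begin{enumerate}
\item $p=7$ and $H^0(Y,\Omega^1_Y)$ has dimension $3$, with characters
$1,2,3$.
\item $p=11$ and $H^0(Y,\Omega^1_Y)$ has dimension $5$, with characters
$1,3,4,5,9$.
\end{enumerate}
In the second case $X$ is not rationally connected.
\end{thm}

\begin{proof}
Set $V:=H^0(Y,\Omega^1_Y)$. By assumption, if one, two or three
eigenforms have nonzero wedge product, then the sum of their characters
is not $0$. Any $p$ elements of $\F_p$ contain a nonempty subsequence
with sum $0$. As $\rk V\geq 3$, it follows that $p\geq 5$.

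Suppose first that some simple subspace has rank at most $2$. Take it
to be $P_1$ in (\ref{adm.say}). Then the set $J:=\{i:k_i>0\}$ has at
least two elements. Let $\Phi_i$ be the set of characters of $P_i$. By
(\ref{mult.eq}), $\Phi_i\cup-\Phi_i=\F_p^*$. Admissible pairs show that
$\Phi_i\cap-\Phi_j=\emptyset$ for distinct $i,j\in J$. Hence the
$\Phi_i$ with $i\in J$ are all equal to one CM type $\Phi$. Take
$a,b,c\in\Phi$ as in Lemma~\ref{triple.lem}(1). If $|J|\geq 3$, choose
basis vectors with these characters from three different summands
indexed by $J$. If $J=\{i,j\}$, we may assume that $k_i\geq 2$; then
choose the first two from $P_i$ and the third from $P_j$. Either way we
get an admissible set whose characters add up to $0$, a contradiction.

Thus every nonzero $G$-stable rational subspace has rank at least $3$.
By Proposition~\ref{ax.prop}, every $G$-stable subspace of $V$ of
dimension at most $3$ is free. In particular, opposite characters do
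not both occur in $V$. So, by (\ref{mult.eq}), the characters of $V$
form a CM type $\Phi$ and they all have the same multiplicity. By
Lemma~\ref{triple.lem}(1) this multiplicity is $1$. Hence
$(p-1)/2=\dim V\geq 3$, and Lemma~\ref{triple.lem}(2) leaves only the two
listed cases.

If $p=11$, then every $g\neq 1$ has age $2$ or $3$ on $V$. The ten
$3$-dimensional $G$-stable subspaces of $V$ are free, and the mean age
of $g$ on them is at least $\frac35\cdot 2>1$. By
Proposition~\ref{rt.prop}, $X$ is not rationally connected.
\end{proof}

\begin{say}[Proof of Theorem~\ref{prime.thm} and
Corollary~\ref{plane.cor}]
If $\alpha(Y)\geq 3$, then we are in the first case of
Theorem~\ref{forms.thm}. Thus $\Alb(Y)$ is a threefold with complex
multiplication by $\Z[\zeta_7]$, of type $\{1,2,3\}$, and $\alpha(Y)=3$.
Since $\Z[\zeta_7]$ is a principal ideal domain, there is only one such
threefold. The forms $x^{j-1}dx/y$ for $j=1,2,3$ show that it is the
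Jacobian of $y^2=x^7+1$. This proves the theorem.

In the situation of the corollary, let $Z$ be the image of $Y$ in
$\Alb(Y)$. It has dimension $d\in\{1,2\}$. There are no invariant
$1$-forms, so $G$ acts nontrivially on $Z$. The quotient $Z/G$ is
dominated by $\PP^N$, hence it is rational by the theorems of L\"uroth
and Castelnuovo. This gives $\phi$. Choose a nonzero $w\in\C(Z)$ on which
$G$ acts by the same character as on $z$. Then $F:=w^p$ and $h:=z/w$ are
invariant, $f=h^p\cdot(F\circ\phi)$, and $Z$ is birational to the cover
$w^p=F$.\qed
\end{say}

\section{Examples}\label{ex.sec}

The extremal examples are quotients of Abelian varieties. Let $g$ be an
automorphism of finite order of an Abelian variety $A$, fixing the
origin. If $g$ acts on $T_0A$ without the eigenvalue $1$ and with age
less than $1$, then $A/\langle g\rangle$ is rationally connected. This
is a special case of \cite[Cor.~25]{KL}.

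Let $E$ be the elliptic curve with an automorphism of order $6$, let
$C_p$ be the smooth projective curve $y^2=x^p+1$ for an odd prime $p$,
and let $J_p$ be its Jacobian. We get the following rationally connected
quotients, where the eigenvalues of $g$ are $\exp(2\pi i r_j)$.

\begin{center}
\renewcommand\arraystretch{1.5}
\begin{tabular}{|c|c|c|c|c|}
\hline
$A$ & $\dim A$ & \emph{Order of $g$} & $r_j$ & \emph{Age}\\
\hline
$E^5$ & $5$ & $6$ & $\frac16,\frac16,\frac16,\frac16,\frac16$ &
$\frac56$\\
$J_5^2$ & $4$ & $10$ & $\frac1{10},\frac3{10},\frac1{10},\frac3{10}$ &
$\frac45$\\
$J_7$ & $3$ & $7$ & $\frac17,\frac27,\frac37$ & $\frac67$\\
\hline
\end{tabular}
\end{center}

These attain the three bounds of Theorem~\ref{main.thm} for $\dim M=1$.
The first shows that $6$ cannot be replaced by $5$ in
Theorem~\ref{kod.thm}(1), and the last is the exception in
Theorem~\ref{prime.thm}. The action of $(\Z/6)^r$ on $(E^5)^r$ gives
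equality in Theorem~\ref{abelian.thm}(1), and the action of $(\Z/7)^r$
on $J_7^r$ gives equality in Theorem~\ref{abelian.thm}(2).

Next let $G=(\Z/6)^m\rtimes S_m$ act on $Y=(E^5)^m$. The quotient is
dominated by $(E^5/\langle g\rangle)^m$, so it is rationally connected.
The space of $1$-forms is the sum of five copies of an irreducible
representation $M$ of dimension $m$. Thus $\alpha_M(Y)=5m$.

For every odd prime $p$, let $\Z/p$ act diagonally on $Y=C_p\times C_p$.
The field of invariants is generated by $y_1$, $y_2$ and $u=x_1/x_2$,
subject to the relation
$$
y_1^2-1=u^p(y_2^2-1).
$$
This is a smooth conic over $\C(u)$ with the rational point $(1,1)$.
Hence the quotient is rational, while $\alpha(Y)=2$.

The second case of Theorem~\ref{forms.thm} occurs as well. Take for $Y$
an Abelian fivefold with complex multiplication by $\Z[\zeta_{11}]$, of
type $\{1,3,4,5,9\}$. No nonempty subset of this set with at most three
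elements has sum divisible by $11$, so there are no invariant forms of
degree $1$, $2$ or $3$.

Finally, if $p_1,\dots,p_r$ are distinct odd primes, then
$C_{p_1}\times\cdots\times C_{p_r}$ is a cyclic cover of $(\PP^1)^r$ of
Albanese dimension $r$. So there is no absolute bound on $\alpha(Y)$
for cyclic covers of composite degree. Whether a bound of the form
$\alpha(Y)\leq c\log|G|$ holds for all finite groups is left open.

\begin{thebibliography}{ACL17}

\bibitem[ACL17]{ACL}
E.~Artal Bartolo, J.~I. Cogolludo-Agust\'{\i}n, and A.~Libgober,
\emph{Albanese varieties of cyclic covers of the projective plane and
orbifold pencils}, Nagoya Math. J. \textbf{227} (2017), 189--213.

\bibitem[AP92]{AP}
A.~Alzati and G.~P. Pirola, \emph{On the holomorphic length of a complex
projective variety}, Arch. Math. (Basel) \textbf{59} (1992), 398--402.

\bibitem[Ax71]{Ax1}
J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93}
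(1971), 252--268.

\bibitem[Ax72]{Ax2}
J.~Ax, \emph{Some topics in differential algebraic geometry I: Analytic
subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972),
1195--1204.

\bibitem[Cat91]{Cat}
F.~Catanese, \emph{Moduli and classification of irregular Kaehler
manifolds (and algebraic varieties) with Albanese general type
fibrations}, Invent. Math. \textbf{104} (1991), 263--289.

\bibitem[CC93]{CC}
F.~Catanese and C.~Ciliberto, \emph{On the irregularity of cyclic
coverings of algebraic surfaces}, Geometry of complex projective
varieties (Cetraro, 1990), Mediterranean Press, Rende, 1993, 89--115.

\bibitem[CM25]{CM}
N.~Chen and O.~Martin, \emph{A primer on measures of irrationality},
arXiv:2509.03783.

\bibitem[dF04]{dF}
M.~de Franchis, \emph{I piani doppi dotati di due o pi\`u differenziali
totali di prima specie}, Rend. Accad. Lincei (5) \textbf{13} (1904),
688--695.

\bibitem[IR96]{IR}
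Y.~Ito and M.~Reid, \emph{The McKay correspondence for finite subgroups
of $\mathrm{SL}(3,\C)$}, Higher-dimensional complex varieties (Trento,
1994), de Gruyter, Berlin, 1996, 221--240.

\bibitem[KL09]{KL}
J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi-Yau varieties},
Algebra, arithmetic, and geometry, Vol.~II, Progr. Math., vol.~270,
Birkh\"auser, Boston, 2009, 179--211. Numbering as in
arXiv:math/0701466.

\bibitem[Kol96]{Kol}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer,
Berlin, 1996.

\bibitem[Lib14]{Lib}
A.~Libgober, \emph{Albanese varieties of abelian covers},
arXiv:1401.5008.

\bibitem[Ran81]{Ran}
Z.~Ran, \emph{On subvarieties of abelian varieties}, Invent. Math.
\textbf{62} (1981), 459--479.

\bibitem[Rei80]{Reid}
M.~Reid, \emph{Canonical $3$-folds}, Journ\'ees de g\'eom\'etrie
alg\'ebrique d'Angers (1979), Sijthoff \& Noordhoff, 1980, 273--310.

\bibitem[Tai82]{Tai}
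Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian
varieties}, Invent. Math. \textbf{68} (1982), 425--439.

\bibitem[Tok99]{Tok}
H.~Tokunaga, \emph{Irreducible plane curves with the Albanese dimension
two}, Proc. Amer. Math. Soc. \textbf{127} (1999), 1935--1940.

\bibitem[Zar31]{Zar}
O.~Zariski, \emph{On the irregularity of cyclic multiple planes}, Ann. of
Math. (2) \textbf{32} (1931), 485--511.

\end{thebibliography}

\end{document}
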